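# Query Complexity of Optimizing Mean-Field Spin Glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** Approximate message passing (AMP) optimizes a mixed $p$-spin Hamiltonian in dimension $N$ up to an explicit energy $\mathsf{ALG}$, using a bounded number of gradient evaluations. Existing proofs that this energy cannot be exceeded assume that the algorithm is stable under perturbations of its input. This paper bounds the number of queries instead, and allows unlimited computation between them. We show that exceeding $\mathsf{ALG}$ by a constant requires $\Omega(N^3)$ adaptive linear queries on the sphere, and $\Omega(N^2)$ on the hypercube. With fewer queries, the success probability is exponentially small in $N$. The first bound is optimal for the spherical 3-spin model, whose query complexity therefore jumps from $O(N)$ to $\Theta(N^3)$ at $\mathsf{ALG}$. The bounds also apply to spherical Langevin dynamics up to time $o(N)$, and to simulated annealing on the hypercube for $o(N)$ sweeps.

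**Index Terms.** Spin glasses, approximate message passing, query complexity, Gaussian conditioning, Langevin dynamics.

## I. Introduction

Consider the problem of maximizing the random polynomial
$$H(x)=\frac1{\sqrt N}\sum_{p=2}^D\gamma_p\langle G^{(p)},x^{\otimes p}\rangle \tag{1.1}$$
over the unit sphere $\Sigma_{\rm sp}\subset\mathbb R^N$ or the hypercube $\Sigma_{\rm Is}=\{\pm N^{-1/2}\}^N$. The tensors $G^{(p)}$ have i.i.d. $\mathcal N(0,1)$ entries. Thus $N\,\mathbb E[H(x)H(x')]=\xi(\langle x,x'\rangle)$, where $\xi(t)=\sum_p\gamma_p^2t^p$.

The algorithms of Subag [4], Montanari [5], and El Alaoui, Montanari and Sellke [6] reach an energy $\mathsf{ALG}$ that is often strictly below the maximum. It is conjectured that no polynomial-time algorithm does better. Following overlap gap arguments in [9], [10], Huang and Sellke [7], [8] proved that $\mathsf{ALG}$ is the limit for algorithms that are $O(1)$-Lipschitz in the disorder (for even $\xi$ on the hypercube). Their results cover gradient methods and Langevin dynamics run for a time independent of $N$; see also [11], [12].

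Stability estimates for an iteration generally deteriorate exponentially in the number of steps. These results therefore leave open whether running for polynomially many steps, or processing gradients in an unstable way, can help. This is the black-box form of the conjecture: how many evaluations of $H$ or its derivatives are needed to exceed $\mathsf{ALG}$?

*Main Contributions*: Theorem 1 shows that at least order $N^3$ scalar queries are needed on the sphere, and at least order $N^2$ on the hypercube. For spherical models of degree three, this determines the query complexity above $\mathsf{ALG}$ up to a constant factor. To our knowledge, no superlinear lower bound at $\mathsf{ALG}$ was known. Related results for planted estimation problems concern eigenvector queries [15], boundedly many first-order iterations [13], and low-degree polynomials [14].

We build on the finite-sample analysis of AMP by Rush and Venkataramanan [1], which develops the conditioning technique of [2], [3]. There, the history of the algorithm is treated as a set of linear constraints on a Gaussian matrix. Each new iterate is split into known terms, a fresh Gaussian term, and a deviation that is small except with exponentially small probability. The constants in [1] deteriorate factorially in the number of steps. We make such a split only at a bounded number of checkpoints, however long the algorithm runs. The exponential bounds let us choose these checkpoints using a small amount of information about the eventual output.

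### A. Assumptions

**Hamiltonian:** The polynomial $\xi\not\equiv0$ is fixed. We regard $G=(G^{(p)})_p$ as a standard Gaussian vector in $\mathcal H=\bigoplus_{p=2}^D(\mathbb R^N)^{\otimes p}$.

**Queries:** A query is any $T\in\mathcal H$, and its answer is the exact value $\langle G,T\rangle$. A value of $H$ costs one query, a gradient $N$ queries, and a Hessian at most $N^2$.

**Algorithm:** Each query, and the output $x$, is an arbitrary measurable function of the earlier answers and an independent random seed.

The symbol $C$ denotes constants that depend only on $\xi$. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm.

Section II defines the thresholds, and Section III states the result. Section IV derives it from a checkpoint lemma, which is proved in Section V. The appendices contain concentration estimates and the application to Langevin dynamics.

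## II. The Algorithmic Thresholds

On the sphere, the threshold is
$$\mathsf{ALG}_{\rm sp}=\int_0^1\sqrt{\xi''(q)}\,dq .$$
For the hypercube, let $\zeta:[0,1]\to[0,\infty)$ be a step function, not necessarily monotone. Let $\Phi_\zeta$ solve
$$\partial_q\Phi+\tfrac12\xi''(q)\big(\partial_z^2\Phi+\zeta(q)(\partial_z\Phi)^2\big)=0,\qquad\Phi(1,z)=|z| .$$
Then
$$\mathsf P(\zeta)=\Phi_\zeta(0,0)-\frac12\int_0^1q\,\xi''(q)\zeta(q)\,dq,\qquad \mathsf{ALG}_{\rm Is}=\inf_\zeta\mathsf P(\zeta).$$
This is the extended Parisi formula of [6]. Incremental AMP comes within any $\epsilon>0$ of these energies using $O_\epsilon(N)$ queries [6], [8]. On the hypercube, the guarantee in [6] assumes that their variational problem has a minimizer. Our lower bounds need no such assumption.

## III. Main Result

**Theorem 1.** *For every $\epsilon>0$ there is $c=c(\xi,\epsilon)>0$ such that the following hold for all sufficiently large $N$.*

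*(a) Every algorithm that makes at most $cN^3$ queries and outputs $x\in\Sigma_{\rm sp}$ satisfies*
$$P\big(H(x)\ge\mathsf{ALG}_{\rm sp}+\epsilon\big)\le e^{-cN}.$$

*(b) Every algorithm that makes at most $cN^2$ queries and outputs $x\in\Sigma_{\rm Is}$ satisfies*
$$P\big(H(x)\ge\mathsf{ALG}_{\rm Is}+\epsilon\big)\le e^{-cN}.$$

*Remarks*:

1. When $D=3$, the whole input can be read with $O(N^3)$ queries. Every energy strictly between $\mathsf{ALG}_{\rm sp}$ and the limiting maximum then has query complexity $\Theta(N^3)$. For $\xi(t)=t^3$, these two energies are $2\sqrt{2/3}\approx1.633$ and approximately $1.657$ [16].

2. Part (a) covers any method using $o(N^2)$ gradients or $o(N)$ Hessians. Part (b) covers Glauber dynamics, simulated annealing and parallel tempering with $o(N^2)$ updates in total, under any adaptive temperature schedule. By a union bound, taking the best of $e^{cN/2}$ runs does not help.

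3. The class in Theorem 1 is incomparable with that of [7], since a Lipschitz algorithm may read its entire input. We do not claim that the exponents are optimal on the hypercube or for $D\ge4$. The conjecture for all polynomial-time algorithms remains open.

The exponential bound also gives a result in continuous time. Fix $\beta\ge0$, let $\mathsf P_x^\perp=I-xx^*$, and consider the Langevin dynamics
$$dx_t=\Big(\beta\,\mathsf P^\perp_{x_t}\nabla H(x_t)-\tfrac{N-1}{N}x_t\Big)dt+\sqrt{2/N}\,\mathsf P^\perp_{x_t}dB_t, \tag{3.1}$$
with $x_0\in\Sigma_{\rm sp}$ independent of $G$. Its stationary density is proportional to $e^{N\beta H}$.

**Corollary 1.** *If $T_N=o(N)$, then $P\big(\sup_{t\le T_N}H(x_t)\ge\mathsf{ALG}_{\rm sp}+\epsilon\big)\to0$ for every $\epsilon>0$.*

## IV. Proof of Theorem 1

We treat the two cases together as far as possible. Set $\ell=2$ on the sphere and $\ell=1$ on the hypercube, so that the query budget is $cN^{\ell+1}$. Write $\Sigma$ and $\mathsf{ALG}$ for the corresponding domain and threshold.

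### A. Notation and Definitions

Let $\varphi(x)=(\gamma_px^{\otimes p})_p\in\mathcal H$, so that $H(x)=\langle G,\varphi(x)\rangle/\sqrt N$. Write its Taylor expansion and remainder as
$$\varphi(u+v)=\sum_{k=0}^D\Lambda_k(u)v^{\otimes k},\qquad\rho(u,v)=\sum_{k>\ell}\Lambda_k(u)v^{\otimes k}.$$
The linear map $\Lambda_k(u)$ is a fixed linear combination of maps that tensor with copies of $u$ and permute factors. For $\|u\|\le1$, it has norm at most $C$ and is $C$-Lipschitz in $u$.

For $v,v'\perp u$ and scalars $s,s'$,
$$\langle\varphi(u+sv),\varphi(u+s'v')\rangle=\xi(\|u\|^2+ss'\langle v,v'\rangle). \tag{4.1}$$
Hence, on $u^\perp$, Taylor terms of different degrees are orthogonal, and the term of degree $k$ has kernel $\xi^{(k)}(\|u\|^2)\langle v,v'\rangle^k/k!$.

Put $R(u,v)=\langle G,\rho(u,v)\rangle/\sqrt N$. For a subspace $V\subset\mathcal H$ with projection $\mathsf P_V$, the *explored parts* $H_V,R_V$ are obtained by replacing $G$ with $\mathsf P_VG$. The *unexplored parts* are $H_V^\perp=H-H_V$ and $R_V^\perp=R-R_V$.

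The following score measures how much of the remainder has been explored:
$$S_V(u,v)^2=\|\mathsf P_V\rho(u,v)\|^2+\frac{\mathbf 1\{\ell=2\}}{N^2}\sum_{r,r'=1}^N\|\mathsf P_V\partial_{v_r}\partial_{v_{r'}}\rho(u,v)\|^2 .$$
It increases with $V$ and is $C$-Lipschitz on $\{\|u\|\le1,\|v\|\le2\}$. Moreover, there are linear maps $L_k=L_k(V,u)$ such that
$$S_V(u,v)=\Big\|\sum_{k=1}^DL_kv^{\otimes k}\Big\|,\qquad\|L_k\|\le C,\qquad\|L_k\|_F^2\le C\,\frac{\dim V}{N^{\ell+1}}\,N^k . \tag{4.2}$$
Indeed, the first component of $L_k$ is $\mathsf P_V\Lambda_k(u)$. It is present only for $k>\ell$, and its squared Frobenius norm is at most $C\dim V$. When $\ell=2$, the second component is
$$T\mapsto N^{-1}(k+1)(k+2)\big(\mathsf P_V\Lambda_{k+2}(u)(T\otimes e_r\otimes e_{r'})\big)_{r,r'}.$$
It has norm at most $C$ and squared Frobenius norm at most $CN^{-2}\dim V$.

### B. Conditional Distribution Lemma

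A *procedure* is a sequence of adaptive queries and draws of auxiliary randomness independent of $G$. For each $N$ its length is bounded. Its history records both the answers and the draws.

**Lemma 1** (Conditional distribution; cf. [1]–[3]). *Let $\mathcal F$ be the history at a stopping time, and let $V$ be the span of the queries made by then. Then*
$$G|_{\mathcal F}\overset d=\mathsf P_VG+\mathsf P_V^\perp G',$$
*where $\mathsf P_VG$ is $\mathcal F$-measurable and $G'$ is an independent copy of $G$.*

*Proof:* We use induction on the number of steps. Auxiliary draws and queries in $V$ do not change the conditional law. Any other query $T$ reveals the coordinate of $G'$ along the known vector $\mathsf P_V^\perp T$, and the orthogonal coordinates are independent of it. For a stopping time, condition on each of its possible values. ∎

The next two lemmas bound the unexplored and explored parts, respectively.

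**Lemma 2.** *In the setting of Lemma 1, let the following be $\mathcal F$-measurable:*

- *a nonempty compact set $\mathcal K\subset\{y:\|y\|^2=\Delta\}$;*
- *a bounded upper semicontinuous function $f$ on $\mathcal K$;*
- *a map $\psi:\mathcal K\to\mathcal H$ with $\langle\psi(y),\psi(y')\rangle=\chi(\langle y,y'\rangle)$, where $\chi$ is a polynomial with nonnegative coefficients.*

*Let $g\sim\mathcal N(0,I_N)$ and $\alpha>0$. With conditional probability at least $1-e^{-\alpha^2N/(2\chi(\Delta))}$,*
$$\max_{y\in\mathcal K}\Big[\frac{\langle\mathsf P_V^\perp G,\psi(y)\rangle}{\sqrt N}+f(y)\Big]\le\mathbb E_g\max_{y\in\mathcal K}\Big[\sqrt{\tfrac{\chi'(\Delta)}N}\langle g,y\rangle+f(y)\Big]+\alpha .$$

*Proof:* Since $|\chi'|\le\chi'(\Delta)$ on $[-\Delta,\Delta]$,
$$\|\mathsf P_V^\perp(\psi(y)-\psi(y'))\|^2\le2\big(\chi(\Delta)-\chi(\langle y,y'\rangle)\big)\le\chi'(\Delta)\|y-y'\|^2 .$$
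Of two Gaussian processes with equal means, the one with smaller increment variances has the smaller expected supremum (Sudakov–Fernique, [21, Theorem 2.2.3]). By Lemma 1, this bounds the conditional mean of the left side. That side is $\sqrt{\chi(\Delta)/N}$-Lipschitz in $G'$, so Gaussian concentration gives the claim. ∎

Let $W^\circ(u)$ be obtained from $\nabla^2H(u)$ by keeping its eigenvectors and replacing its ordered eigenvalues with the $N$ quantiles of the semicircle law of radius $2\sqrt{\xi''(\|u\|^2)}$.

**Lemma 3.** *Fix $\eta\in(0,1)$. For any procedure and large $N$, the following hold with probability at least $1-e^{-N}$, simultaneously for $V=\mathcal H$ and every query span $V$ that occurs.*

*(a) The derivatives of $H_V$ of order at most three have operator norm at most $C$ on the ball of radius $5$.*

*(b) If $\|u\|\le1$, $\|v\|\le2$ and $S_V(u,v)\le2\eta$, then $|R_V(u,v)|\le C\sqrt\eta$. When $\ell=2$, also $\|\nabla_v^2R_V(u,v)\|_F\le C\eta\sqrt N$.*

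*(c) $\sup_{\|u\|\le1}\|\nabla^2H(u)-W^\circ(u)\|_F\le\epsilon_N\sqrt N$ for a deterministic sequence $\epsilon_N\to0$.*

The proof is in Appendix A.

### C. Main Checkpoint Lemma

**Lemma 4.** *Fix $K\ge1$ and $\eta\in(0,1)$. There are $c>0$ and $J_*<\infty$ such that the following holds for large $N$. Let $x=x(G)\in\Sigma$ be the output of a deterministic algorithm making at most $cN^{\ell+1}$ queries. Let $\mathcal S$ be an event determined by $G$, with $P(\mathcal S)\ge e^{-cN}$.*

*There is a procedure with successive stopping times, called checkpoints, indexed by $j=0,\dots,J\le J_*$. At checkpoint $j$ it has history $\mathcal F_j$, query span $V_j$, and an $\mathcal F_j$-measurable point $u_j\in\operatorname{conv}\Sigma$. It queries all derivatives of $H$ of order at most $\ell$ at $u_j$ before checkpoint $j+1$.*

*Let $P_0$ be the joint law of $G$ and the history. There is a second joint law $\tilde P$, with $\tilde P(\mathcal S)=1$, that has these properties.*

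*(a) If $P_0(E)\le e^{-\mu N}$ with $\mu>0$, then $\tilde P(E)\le13/(K\mu)$.*

*(b) For $i<j$ and any $\mathcal F_i$-measurable symmetric matrix $B$,*
$$\tilde{\mathbb E}\big[\,|\langle u_j-u_i,B(u_j-u_i)\rangle|\,\mathbf 1\{j\text{ is reached}\}\,\big|\,\mathcal F_i\big]\le\|B\|_F\sqrt{2K/N}.$$

*(c) With $\tilde P$-probability at least $3/4$, we have $u_J=x$ and*
$$S_{V_{i+1}}(u_i,u_j-u_i)\le2\eta\qquad\text{for all }0\le i<j\le J .$$

### D. Remarks on Lemma 4

The point $u_j$ is a conditional mean of the final output, and need not be a point that the algorithm visits. Under $\tilde P$, an observer of the algorithm receives weak hints about $x$. Under $P_0$, the hints are replaced by noise, so Lemmas 1–3 apply. Part (a) transfers their conclusions to $\tilde P$.

Part (b) says that an increment cannot align with a known gradient, or with a few exceptional eigenvectors of a known Hessian. Part (c) says that its Taylor remainder is almost unexplored when the increment becomes known. On the sphere, the terms of degree three and higher are therefore negligible. For short increments this follows from smoothness, and for long ones from (c).

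*Comparison with earlier work*: Regularizing a measure by weak Gaussian observations is an idea from stochastic localization [17], [18]. Orthogonal increments and uniform control of Hessian spectra appear in [4]. On the hypercube, we use the control interpretation of the Parisi equation [20] and its Legendre transform, as in [6]. The new step is the construction of such increments for an arbitrary query algorithm.

### E. Proof of Theorem 1: Common Estimates

Suppose that $\mathcal S=\{H(x)\ge\mathsf{ALG}+\epsilon\}$ has probability greater than $e^{-cN}$. Fix a seed for which this remains true, and apply Lemma 4. We will show that $H(x)<\mathsf{ALG}+\epsilon$ with positive $\tilde P$-probability, contradicting $\tilde P(\mathcal S)=1$.

Put
$$y_j=u_{j+1}-u_j,\qquad\Delta_j=\|y_j\|^2,\qquad q_j=\|u_0\|^2+\sum_{i<j}\Delta_i .$$
Let $\alpha\in(0,1)$ be a tolerance, to be chosen in terms of $\xi$ and $\epsilon$. We discard the events on which any of the following fails:

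- the conclusions of Lemma 3;
- the bounds $|H(u_0)|\le\alpha$ and $|R^\perp_{V_{j+1}}(u_j,y_j)|\le\alpha$;
- the $O(N)$ applications of Lemma 2 made below.

The construction in Section V has $V_0=\{0\}$. Under $P_0$, each variable in the second item is thus conditionally centered Gaussian with variance at most $C/N$. The discarded events have total $P_0$-probability at most $e^{-\alpha^2N/C}$ for large $N$. Choose $K=K(\alpha)$ so that their $\tilde P$-probability is at most $1/8$. Then choose $\eta\le\alpha^2$, and finally take $c$ from Lemma 4.

We work on the remaining part of the event in Lemma 4(c). The symbol $o(1)$ denotes quantities that tend to zero there in $\tilde P$-probability.

Lemma 4(b) with $B=ww^*$ gives
$$\langle w,u_j-u_i\rangle=o(1)\quad\text{for every bounded }\mathcal F_i\text{-measurable }w. \tag{4.3}$$
Consequently $\|u_j\|^2=q_j+o(1)$, $\|u_j-u_i\|^2=q_j-q_i+o(1)$, and $q_J=1+o(1)$. Lemmas 3(b) and 4(c), with the bound on the unexplored remainder, give
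$$|R(u_j,y_j)|\le C\alpha . \tag{4.4}$$

We next describe the unexplored Hamiltonian around $u_i$. For $i\ge1$, let $\hat y$ be the component of $y_{i-1}$ orthogonal to $u_{i-1}$. Set $E_i=\{u_{i-1},u_i\}^\perp$ and
$$\psi_i(y)=\rho(u_{i-1},\hat y+y)-\rho(u_{i-1},\hat y),\qquad y\in E_i .$$
For $i=0$, set $E_0=u_0^\perp$ and $\psi_0(y)=\varphi(u_0+y)-\varphi(u_0)$.

The derivatives of $H_{V_i}^\perp$ of order at most $\ell$ vanish at $u_{i-1}$, and $\|\hat y-y_{i-1}\|=o(1)$ by (4.3). Hence, uniformly for $\|y\|\le2$,
$$\langle\mathsf P_{V_i}^\perp G,\psi_i(y)\rangle/\sqrt N=H^\perp_{V_i}(u_i+y)-H^\perp_{V_i}(u_i)+o(1). \tag{4.5}$$
The same holds after truncating both sides at degree one or two in $y$.

By (4.1), $\psi_i$ has a kernel $\chi_i$ with nonnegative coefficients. We have $\chi_0'(t)=\xi'(q_0+t)$ and, for $i\ge1$,
$$\chi_i'(t)=\xi'(q_i+t)-\xi'(q_{i-1})-\mathbf 1\{\ell=2\}\,\xi''(q_{i-1})(\Delta_{i-1}+t)+o(1), \tag{4.6}$$
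where the error is coefficientwise. Truncating $\psi_i$ at a given degree truncates $\chi_i$ at that degree.

We apply Lemma 2 for each $\Delta\in\{1/N,2/N,\dots,4\}$. This suffices because, by (4.3), $u_j-u_i$ is within $o(1)$ of a vector in $E_i$ whose squared norm lies on this grid.

### F. Proof of Theorem 1(a)

Fix a small $\delta>0$, and call step $j$ *long* if $\Delta_j\ge\delta$. With probability $1-o(1)$ on our event, there are at most $2/\delta$ long steps. Define
$$\sigma_0=0,\qquad\sigma_{j+1}=\xi'(q_j)+\xi''(q_j)\Delta_j,\qquad\omega_j=\sigma_{j+1}-\sigma_j .$$
Convexity of $\xi'$ gives $\sigma_j\le\xi'(q_j)$, and so $\omega_j\ge\xi''(q_j)\Delta_j$. Write
$$H(u_{j+1})-H(u_j)=A_j+R(u_j,y_j),\qquad A_j=\langle\nabla H(u_j),y_j\rangle+\tfrac12\langle y_j,\nabla^2H(u_j)y_j\rangle .$$
For short steps, $|R(u_j,y_j)|\le C\Delta_j^{3/2}$. Using (4.4) for long steps, we obtain
$$\sum_j|R(u_j,y_j)|\le C\sqrt\delta+C\alpha/\delta . \tag{4.7}$$
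It remains to bound $A_j$.

*Case 1: step $j-1$ is short.* Expand the gradient and Hessian around $u_{j-1}$. The vector $\nabla H(u_{j-1})+\nabla^2H(u_{j-1})y_{j-1}$ is $\mathcal F_j$-measurable, so it contributes $o(1)$ by (4.3). By Lemmas 3(c) and 4(b), replacing $\nabla^2H(u_{j-1})$ with $W^\circ(u_{j-1})$ costs $o(1)$. Therefore
$$\begin{aligned}A_j&\le\sqrt{\xi''(q_{j-1})}\,\Delta_j+C\big(\Delta_{j-1}\sqrt{\Delta_j}+\sqrt{\Delta_{j-1}}\,\Delta_j\big)+o(1)\\&\le\sqrt{\Delta_j\omega_j}+C\sqrt\delta\,(\Delta_{j-1}+\Delta_j)+o(1).\end{aligned} \tag{4.8}$$

*Case 2: $j=0$, or step $j-1$ is long.* Put $W=W^\circ(u_{j-1})$ and $a^2=\xi''(\|u_{j-1}\|^2)$, with $W=0$ and $a=0$ if $j=0$. The explored gradient again contributes $o(1)$. For $j\ge1$, the explored Hessian is
$$\nabla^2H_{V_j}(u_j)=\nabla^2H(u_{j-1})+\nabla_v^2R_{V_j}(u_{j-1},y_{j-1})=W+B_j ,$$
where $\|B_j\|_F\le C\eta\sqrt N$ by Lemmas 3 and 4(c). For $j=0$, it is zero.

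Apply Lemma 4(b) to $B_j$ on the $\mathcal F_j$-measurable event that this norm bound holds and step $j-1$ is among the first $2/\delta$ long steps. The sum of the corresponding terms $|\langle y_j,B_jy_j\rangle|$ has expectation at most $C\eta\sqrt K/\delta$. We take $\eta$ small enough that this sum is at most $\alpha$, except with $\tilde P$-probability $1/8$.

Now apply Lemma 2 to $\psi_j$ truncated at degree two, with $\mathcal K=\{y\in E_j:\|y\|^2=\Delta\}$ and $f(y)=\frac12\langle y,Wy\rangle$. Let $b^2$ be the derivative of the truncated kernel at $\Delta$. Put
$$\omega=a^2\Delta+b^2,\qquad\kappa=\sqrt{\omega/\Delta}+\alpha,\qquad\lambda=\kappa+a^2/\kappa .$$
Since $\kappa\ge a+\alpha$, the number $\lambda$ is separated from the spectrum of $W$, uniformly in $N$ and $\Delta$. The Stieltjes transform of the semicircle law gives $N^{-1}\operatorname{Tr}(\lambda-W)^{-1}=1/\kappa+o(1)$. Completing the square,
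$$\begin{aligned}\mathbb E_g\max_{y\in\mathcal K}\Big[\frac{b\langle g,y\rangle}{\sqrt N}+\tfrac12\langle y,Wy\rangle\Big]&\le\frac{\lambda\Delta}2+\frac{b^2}{2N}\operatorname{Tr}(\lambda-W)^{-1}\\&=\frac{\kappa\Delta}2+\frac\omega{2\kappa}+o(1)\le\sqrt{\Delta\omega}+2\alpha+o(1).\end{aligned}$$
When $\Delta=\Delta_j+o(1)$, (4.6) gives $\omega=\omega_j+o(1)$. By (4.5),
$$A_j\le\sqrt{\Delta_j\omega_j}+3\alpha+\tfrac12|\langle y_j,B_jy_j\rangle|+o(1). \tag{4.9}$$

Combining (4.7)–(4.9),
$$H(x)\le\sum_j\sqrt{\Delta_j\omega_j}+C\sqrt\delta+C\alpha/\delta+o(1). \tag{4.10}$$
Let $\sigma(q)$ vanish on $[0,q_0)$ and interpolate linearly between the points $(q_j,\sigma_j)$, with a jump if $\Delta_j=0$. On $[q_j,q_{j+1}]$ it lies below the tangent to $\xi'$ at $q_j$. Thus $\sigma$ is nondecreasing and $\sigma\le\xi'$. For any positive nondecreasing continuous $h$ on $[0,q_J]$, integration by parts gives
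$$\sum_j\sqrt{\Delta_j\omega_j}=\int\sqrt{\sigma'}\le\frac12\int h+\frac12\int\frac{d\sigma}h\le\frac12\int\Big(h+\frac{\xi''}h\Big).$$
Letting $h$ decrease to $\sqrt{\xi''}$ bounds the sum by $\mathsf{ALG}_{\rm sp}+o(1)$.

Choose $\delta$, and then $\alpha$, so that the errors in (4.10) are below $\epsilon/2$. Then $H(x)<\mathsf{ALG}_{\rm sp}+\epsilon$ with $\tilde P$-probability at least $1/2-o(1)$. This is the required contradiction. ∎

### G. Proof of Theorem 1(b)

Fix a step function $\zeta$ with $\mathsf P(\zeta)\le\mathsf{ALG}_{\rm Is}+\epsilon/4$. In this subsection, constants may also depend on $\zeta$.

*The potential.* Use $\tau=\xi'(q)$ as the time variable. Let $q(\tau)$ be the inverse function, with $q(\tau)=0$ for $\tau<0$. Fix a small $\theta>0$, and put $\tau_*=\xi'(1)+(C_1+1)\theta$, where $C_1$ is the constant in (4.14) below. Regard $\zeta$ as a function of $\tau$, extended by zero beyond $\xi'(1)$. Let $\Phi$ solve
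$$\partial_\tau\Phi+\tfrac12\big(\partial_z^2\Phi+\zeta(\partial_z\Phi)^2\big)=0,\qquad\Phi(\tau_*,z)=|z| .$$
The Cole–Hopf formula shows that $\Phi$ is 1-Lipschitz in $z$ and uniformly $\frac12$-Hölder in $\tau$. It also gives $\Phi(0,0)\le\Phi_\zeta(0,0)+C\sqrt\theta$.

Write $Z(\tau,\tau')=\int_\tau^{\tau'}\zeta$. Apply Itô's formula to a Brownian motion with drift $m\zeta$, and use $mp-p^2/2\le m^2/2$. For $g_1\sim\mathcal N(0,1)$, this gives
$$\mathbb E\,\Phi\big(\tau',z+mZ(\tau,\tau')+\sqrt{\tau'-\tau}\,g_1\big)\le\Phi(\tau,z)+\tfrac12m^2Z(\tau,\tau'). \tag{4.11}$$
For $|m|\le1$ and $u\in\operatorname{conv}\Sigma_{\rm Is}$, define
$$\Psi(\tau,m)=\inf_z[\Phi(\tau,z)-mz],\qquad U(\tau,u)=\frac1N\sum_{r=1}^N\Psi\big(\tau,\sqrt N\langle u,e_r\rangle\big).$$
Taking $z=0$ in the infimum, and $\tau'=\tau_*$ in (4.11), gives
$$U(0,u)\le\Phi(0,0),\qquad U(\tau,u)\ge\tfrac12\|u\|^2Z(\tau,\tau_*). \tag{4.12}$$
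As a function of $m\in[-1,1]$, $\Psi$ is finite, concave and upper semicontinuous, hence continuous. It is also uniformly Hölder in $\tau$. By Dini's theorem, restricting the infimum to a large fixed interval changes $\Psi$ by at most $\alpha$, uniformly in $(\tau,m)$.

*One segment.* Set $q_{-1}=0$. For $i<j$, we claim that
$$H(u_j)-H(u_i)+U(\tau+\omega,u_j)\le U(\tau,u_i)-\tfrac12q_iZ(\tau,\tau+\omega)+C\sqrt\alpha+o(1) \tag{4.13}$$
for all $\tau\ge0$ with $\tau+\omega\le\tau_*-\theta/2$, in each of two cases:

- (I) $\omega=\xi'(q_j)-\xi'(q_{i-1})$;
- (II) $j=i+1$ and $\omega=\xi'(q_i)-\xi'(q_{i-1})$.

In case (I), the $V_i$-explored part of $H(u_j)-H(u_i)$ is at most $C\sqrt\eta+o(1)$, by (4.3) and Lemmas 3(b) and 4(c). Its unexplored part is given by (4.5), and we take $\psi=\psi_i$. In case (II), (4.3) and (4.4) leave only the unexplored linear term, up to $C\alpha+o(1)$. Here we take $\psi$ to be the linear part of $\psi_i$. In both cases, (4.6) shows that the kernel $\chi$ of $\psi$ satisfies $\chi'(\Delta)=\omega+o(1)$ when $\Delta=q_j-q_i+o(1)$.

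By Hölder continuity, it suffices to treat the finitely many $\tau\in\alpha\mathbb Z\cap[0,\tau_*]$. Let $m=\sqrt Nu_i$. Choose an $\mathcal F_i$-measurable vector $z$ with bounded entries, such that $z_r$ attains $\Psi(\tau,m_r)$ to within $\alpha$. Put $\tau'=\tau+\chi'(\Delta)$, considering only those $\Delta$ for which $\tau'\le\tau_*$. Apply Lemma 2 with
$$f(y)=\max\big\{U(\tau',u_i+Y):u_i+Y\in\operatorname{conv}\Sigma_{\rm Is},\ \|Y-y\|\le\alpha,\ |\langle Y,z\rangle|\le\alpha\sqrt N\big\}.$$
The set $\mathcal K$ consists of the $y\in E_i$ with $\|y\|^2=\Delta$ for which such a $Y$ exists. By (4.3), $Y=u_j-u_i$ is admissible, except with probability $o(1)$.

To bound the comparison process, use the entries of
$$z'=z+Z(\tau,\tau')m+\sqrt{\tau'-\tau}\,g$$
in the infima defining $U(\tau',u_i+Y)$. Since $y\perp u_i$, we have $|\langle Y,u_i\rangle|\le\alpha$. Hence
$$\sqrt{\tfrac{\tau'-\tau}N}\langle g,y\rangle+f(y)\le\frac1N\sum_r\big[\Phi(\tau',z'_r)-m_rz'_r\big]+C\alpha\Big(1+\frac{\|g\|}{\sqrt N}\Big).$$
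The right side does not depend on $y$. By (4.11), its expectation is at most $U(\tau,u_i)-\frac12\|u_i\|^2Z(\tau,\tau')+C\alpha$. This proves (4.13).

*Summing over segments.* The bounds (4.13) hold simultaneously, so we may choose the segments after seeing the path. Since $\sum_j\Delta_j\le2$, there is a scale $\delta\in\{\theta,\theta^2,\dots,\theta^{\lceil2/\theta\rceil}\}$ for which the $\Delta_j$ lying in $[\theta\delta,\delta)$ sum to at most $\theta$.

Make each step with $\Delta_j\ge\delta$ a segment of type (II). Divide each run of remaining steps into segments of type (I), closing a segment when its sum reaches $\delta$ or the run ends. Each such sum is less than $2\delta$. There are at most $7/\delta$ segments in total.

Start a clock at $\tau=0$ and advance it by $\omega$ across each segment. By induction, after a segment ending at $j$ the clock reads
$$\xi'(q_{j-1})+\sum_{j'}\big[\xi'(q_{j'})-\xi'(q_{j'-1})\big],$$
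where $j'\le j$ ranges over the right endpoints of type (I) segments. By the choice of $\delta$, the sum is at most $C(\theta+\theta\delta\cdot7/\delta)$. Thus, throughout a segment starting at $i$,
$$\tau\le\xi'(q_i)+C_1\theta , \tag{4.14}$$
where $C_1$ depends only on $\xi$. In particular, (4.13) applies to every segment.

Sum (4.13) over the segments, and use (4.12) at both ends with $\|x\|=1$. By (4.14),
$$H(x)\le\Phi_\zeta(0,0)+C\sqrt\theta-\frac12\int_0^{\xi'(1)}q(\tau-C_1\theta)\,\zeta(\tau)\,d\tau+C\sqrt\alpha\,\theta^{-\lceil2/\theta\rceil}+o(1).$$
The first three terms converge to $\mathsf P(\zeta)$ as $\theta\to0$. Choosing $\theta$, and then $\alpha$, small enough gives the contradiction. ∎

## V. Proof of Lemma 4

### A. Mathematical Preliminaries

Let $x$ be a random vector in the unit ball, with mean $m$. An *observation of strength $s$* is $Y=x+g/\sqrt{sN}$, where $g$ is an independent standard Gaussian vector. Define
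$$\Gamma(s)=\mathbb E\|\mathbb E[x|Y]-m\|^2\le1 .$$
Call the law of $x$ *$K$-stable* if $\Gamma(s)\le Ks$ for all $s\in\{1/N,2/N,\dots,1\}$. Since $\Gamma$ is nondecreasing, this implies $\Gamma(s)\le2Ks$ for all $s\ge1/N$.

The next lemma is the source of the exponents in Theorem 1. Its proof smooths each tensor factor with independent noise, a device also used in PAC-Bayesian bounds for tensor norms [19].

**Lemma 5.** *Let $x$ have a $K$-stable law, and put $w=x-m$.*

*(a) $\|\operatorname{Cov}(x)\|_F^2\le2K/N$.*

*(b) For every $k\ge0$ and $\theta>0$, there are $\varepsilon>0$ and $N_0$, depending only on $(k,\theta,K)$, with the following property. If $N\ge N_0$, and $L$ is a linear map from $(\mathbb R^N)^{\otimes k}$ to a Euclidean space with $\|L\|\le1$ and $\|L\|_F^2\le\varepsilon N^k$, then $\mathbb E\|Lw^{\otimes k}\|^2\le\theta$.*

*Proof:* (a) Let $M=\operatorname{Cov}(x)\preceq I$. Comparing the conditional mean with the best linear estimator gives
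$$K/N\ge\Gamma(1/N)\ge\operatorname{Tr}\big[M^2(I+M)^{-1}\big]\ge\tfrac12\|M\|_F^2 .$$

(b) We use induction on $k$. For $k=0$, take $\varepsilon=\theta$.

Let $k\ge1$ and $s\ge1/N$. Put $Y_r=w+g_r/\sqrt{sN}$ for $1\le r\le2k-1$, with independent standard Gaussian vectors $g_r$. Together these are equivalent to one observation of strength $(2k-1)s$. Define $X\in\mathbb R^N$ by
$$\langle X,z\rangle=\big\langle L(Y_1\otimes\cdots\otimes Y_k),\,L(Y_{k+1}\otimes\cdots\otimes Y_{2k-1}\otimes z)\big\rangle .$$
Multilinearity gives $\mathbb E\langle X,w\rangle=\mathbb E\|Lw^{\otimes k}\|^2$. Since $X$ is a function of the observations, Cauchy–Schwarz yields
$$\big(\mathbb E\|Lw^{\otimes k}\|^2\big)^2\le\Gamma((2k-1)s)\,\mathbb E\|X\|^2\le4kKs\,\mathbb E\|X\|^2 . \tag{5.1}$$

We have $\mathbb E[Y_rY_r^*|w]=ww^*+I/(sN)\preceq5I$. Integrating out the last $k-1$ observations and using $\|L^*\|\le1$,
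$$\mathbb E\|X\|^2\le5^{k-1}\mathbb E\|L(Y_1\otimes\cdots\otimes Y_k)\|^2=5^{k-1}\sum_{A\subset[k]}s^{-|A|}\,\mathbb E\|L_Aw^{\otimes(k-|A|)}\|^2 .$$
Here $L_A$ fills the factors indexed by $A$ with coordinate vectors in all $N^{|A|}$ ways, applies $L$, and lists the results multiplied by $N^{-|A|/2}$. Thus
$$\|L_A\|\le1,\qquad\|L_A\|_F^2=N^{-|A|}\|L\|_F^2\le\varepsilon N^{k-|A|}.$$

The term $A=\emptyset$ is at most $4^k$. First choose $s$ so that $4kKs\,5^{k-1}(4^k+1)\le\theta^2$. By the induction hypothesis, we can then choose $\varepsilon$ and $N_0\ge1/s$ so that the other terms sum to at most one. The result follows from (5.1). ∎

Together with (4.2) and Jensen's inequality, this has the following consequence. For every $\theta>0$, there is $c>0$ such that, for large $N$ and every $K$-stable law,
$$\dim V\le2cN^{\ell+1},\ \|u\|\le1\quad\Longrightarrow\quad\mathbb E\,S_V(u,x-m)\le\theta . \tag{5.2}$$

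Let $C_0$ be the Lipschitz constant of $S_V$, and set $J_*=\lceil80C_0^2/\eta^2\rceil$. Choose $c\le1/K$ so that (5.2) holds with $\theta=\eta/(20J_*)$.

### B. Step 1: Constructing the Two Laws

Under $\tilde P$, draw $G$ conditionally on $\mathcal S$, and let $x=x(G)$. An observer performs the following stages for $j=0,1,\dots$. Throughout, $V$ is the span of all queries made so far.

1. While the conditional law of $x$ given the history is not $K$-stable, choose the smallest grid value $s$ with $\Gamma(s)>Ks$, and receive an observation of that strength. Abort once the total strength received over all stages exceeds $20/K$.

2. Declare checkpoint $j$, and set $u_j=\tilde{\mathbb E}[x|\mathcal F_j]$. Abort if $j=J_*$.

3. Query all derivatives of $H$ of order at most $\ell$ at $u_j$. Receive the bit $\mathbf 1\{S_V(u_j,x-u_j)>\eta\}$, and abort if it is one.

4. Resume the original algorithm. Before each of its queries $T$, receive the bit $\mathbf 1\{S_{V+\mathbb RT}(u_j,x-u_j)>\eta\}$. If it is zero, make the query. If it is one, postpone the query and begin stage $j+1$.

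5. If the original algorithm has no queries left, declare the final checkpoint $J=j+1$, with $u_J=x$.

Each observation has strength at least $1/N$, so the number of operations is bounded. For large $N$, every subspace above has dimension at most $cN^{\ell+1}+3J_*N^\ell\le2cN^{\ell+1}$.

Fix versions of the conditional laws, supported on $\Sigma$, successively along the history. All decisions of the observer are then measurable functions of the history.

Define $P_0$ using these same functions, with three changes:

- $G$ is unconditioned;
- each observation is replaced by $g/\sqrt{sN}$;
- each bit is replaced by an independent Bernoulli$(N^{-4})$ variable.

Under $P_0$, the observer is a procedure in the sense of Section IV-B.

### C. Step 2: Showing (a) Holds

Any strength that is used satisfies $Ks<\Gamma(s)\le1$. The total strength is therefore at most $21/K$.

We apply the chain rule for relative entropy, revealing $G$ first. Conditioning on $\mathcal S$ costs at most $cN$. An observation of strength $s$ costs $sN/2$. There are at most $N^3+2J_*$ bits, of which at most $J_*$ equal one, so the bits cost $O(\log N)$ in total. Thus, for large $N$,
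$$D(\tilde P\|P_0)\le cN+\frac{21N}{2K}+O(\log N)\le\frac{12N}K .$$
The data processing inequality gives
$$\tilde P(E)\log\frac1{P_0(E)}\le D(\tilde P\|P_0)+\log2, \tag{5.3}$$
and (a) follows.

### D. Step 3: Showing (b) Holds

At every checkpoint, the conditional law of $x$ is $K$-stable. This includes the final checkpoint in item 5, where the law is a point mass. By conditional Jensen's inequality,
$$\tilde{\mathbb E}\big[(u_j-u_i)(u_j-u_i)^*\mathbf 1\{j\text{ is reached}\}\,\big|\,\mathcal F_i\big]\preceq\operatorname{Cov}(x|\mathcal F_i).$$
The left side of (b) is therefore at most $\operatorname{Tr}[\,|B|\operatorname{Cov}(x|\mathcal F_i)]$. Now apply Cauchy–Schwarz and Lemma 5(a).

### E. Step 4: Showing (c) Holds

Under $\tilde P$, the conditional mean of $x$ is a martingale in the unit ball. The expected sum of its squared increments is at most one. We bound the probability of each type of abort.

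*Item 1.* An observation of strength $s$ produces a conditional expected squared increment greater than $Ks$. The expected total strength is therefore at most $1/K$. By Markov's inequality, this abort has probability at most $1/20$.

*Item 2.* Suppose that stage $j$ ends by postponing $T$, and checkpoint $j+1$ is reached. The space $V'=V_{j+1}+\mathbb RT$ is $\mathcal F_{j+1}$-measurable. The last bit shows that $S_{V'}(u_j,x-u_j)>\eta$ almost surely given $\mathcal F_{j+1}$. On the other hand, (5.2) gives
$$\tilde{\mathbb E}\big[S_{V'}(u_j,x-u_{j+1})\,\big|\,\mathcal F_{j+1}\big]\le\eta/2 .$$
It follows that $\|u_{j+1}-u_j\|\ge\eta/(2C_0)$. The probability of $J_*$ such increments is at most $4C_0^2/(J_*\eta^2)\le1/20$.

*Item 3.* The span after the derivative queries is already $\mathcal F_j$-measurable, although their answers are not. By (5.2) and Markov's inequality, the abort probability given $\mathcal F_j$ is at most $1/(20J_*)$. The total over all stages is at most $1/20$.

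Hence the observer finishes with $u_J=x$ with probability at least $17/20$.

It remains to bound the scores. Fix $i<j$, condition on $\mathcal F_j$, and put $v=x-u_i$ and $Y=u_j-u_i=\mathbb Ev$. The bits received in stage $i$ show that $S_{V_{i+1}}(u_i,v)\le\eta$ almost surely. Let $v'$ be an independent copy of $v$. By Lemma 5(a), both $\langle v,v'\rangle$ and $\langle v,Y\rangle$ are within $C(K/N)^{1/4}$ of $\|Y\|^2$ in $L^2$. Therefore, for $k\le D$,
$$\|\mathbb Ev^{\otimes k}-Y^{\otimes k}\|^2=\mathbb E\langle v,v'\rangle^k-2\,\mathbb E\langle v,Y\rangle^k+\|Y\|^{2k}\le C(K/N)^{1/4}.$$
The representation (4.2) and Jensen's inequality now give
$$S_{V_{i+1}}(u_i,Y)\le\mathbb E\,S_{V_{i+1}}(u_i,v)+C(K/N)^{1/8}\le2\eta$$
for large $N$. ∎

## Appendix A: Proof of Lemma 3

Let $V_t$ now denote the span after $t$ queries. We may append queries until the span is $\mathcal H$. For a fixed linear map $A$ on $\mathcal H$, put $M_t=A\mathsf P_{V_t}G$ and $Q_t=A\mathsf P_{V_t}A^*$. By Lemma 1, $\exp(\langle z,M_t\rangle-\frac12\langle z,Q_tz\rangle)$ is a martingale for each $z$. In the scalar case, the maximal inequality gives
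$$P(\exists t:|M_t|\ge a,\ Q_t\le b)\le2e^{-a^2/(2b)}. \tag{A.1}$$
In the vector case, average over standard Gaussian $z$, as in the method of mixtures [22]. Since $\log\det(I+Q_t)\le\operatorname{Tr}Q_t$,
$$P\big(\exists t:\|M_t\|^2\ge(1+\|A\|^2)(\operatorname{Tr}Q_t+2a)\big)\le e^{-a}. \tag{A.2}$$
Each of the estimates below fails with probability at most $e^{-2N}$.

(a) Apply (A.1) with $a=C\sqrt N$ and $b=1$ to the tensors $z_1\otimes\cdots\otimes z_p$, where each $z_r$ lies in a $1/(2D)$-net of the sphere. There are $e^{O(N)}$ such tensors. By multilinearity, every component of $\mathsf P_{V_t}G$ has injective norm at most $2C\sqrt N$. This implies the derivative bounds.

(b) Take an $\eta$-net of the pairs $(u,v)$, of size at most $(C/\eta)^{2N}$. At the net point nearest to a pair with $S_V\le2\eta$, the score is at most $C\eta$.

For the first bound, apply (A.1) with $A=\langle\,\cdot\,,\rho(u,v)\rangle$, $b=C^2\eta^2$ and $a=C'\sqrt{\eta N}$, for a large enough constant $C'$. For the second, apply (A.2) with $A=(\langle\,\cdot\,,\partial_{v_r}\partial_{v_{r'}}\rho(u,v)\rangle)_{r,r'}$ and $a=\eta^2N^2$. Here $\|A\|\le C$ and $\operatorname{Tr}Q_t\le N^2S_{V_t}(u,v)^2$.

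A union bound proves both estimates on the net. Part (a) extends them to all pairs, with errors $C\eta$ and $C\eta\sqrt N$, respectively.

(c) Put $d(u)=\|\nabla^2H(u)-W^\circ(u)\|_F$. For fixed $u$, (4.1) shows that the compression of $\nabla^2H(u)$ to $u^\perp$ is a GOE matrix with off-diagonal variance $\xi''(\|u\|^2)/N$. The remaining row and column have bounded expected squared norm. Wigner's theorem, with convergence of second moments, gives $\sup_u\mathbb E\,d(u)=o(\sqrt N)$.

By the Hoffman–Wielandt inequality, $d(u)$ is $C/\sqrt N$-Lipschitz in $G$. It therefore exceeds its mean by $N^{1/4}$ with probability at most $e^{-N^{3/2}/C}$. Take a union bound over an $N^{-1/4}$-net of the unit ball. On the event in (a), $d$ is $C\sqrt N$-Lipschitz in $u$, which completes the proof. ∎

## Appendix B: Proof of Corollary 1

Let $t'=\lfloor Nt\rfloor/N$. Define a second diffusion on the sphere by replacing $\nabla H(x_t)$ in (3.1) with $\nabla H(x_{t'})$. It can be simulated up to time $T_N$, and its best grid point can be selected, with $(NT_N+1)(N+1)=o(N^3)$ queries. By Theorem 1(a), the event
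$$E=\Big\{\max_{t\le T_N}H(x_{t'})\ge\mathsf{ALG}_{\rm sp}+\epsilon/2\Big\}$$
has probability at most $e^{-cN}$ for this diffusion.

The net argument in Appendix A shows that the suprema of $\|\nabla H\|$ and $\|\nabla^2H\|$ on the unit ball have moments of all orders bounded in $N$. By Girsanov's theorem, the relative entropy of the original law of $(G,(x_t))$ with respect to the modified law is at most
$$\frac{N\beta^2}4\int_0^{T_N}\mathbb E\|\nabla H(x_t)-\nabla H(x_{t'})\|^2dt=O(T_N)=o(N).$$
Inequality (5.3) shows that $E$ has probability $o(1)$ under (3.1).

Finally, the Burkholder–Davis–Gundy inequality gives $\mathbb E\sup\|x_t-x_{t'}\|^6=O(N^{-3})$ on each grid interval. There are $o(N^2)$ intervals, so $\sup_{t\le T_N}|H(x_t)-H(x_{t'})|\to0$ in probability. ∎

## References

[1] C. Rush and R. Venkataramanan, "Finite sample analysis of approximate message passing algorithms," *IEEE Trans. Inf. Theory*, 2018.

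[2] E. Bolthausen, "An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model," *Commun. Math. Phys.*, 2014.

[3] M. Bayati and A. Montanari, "The dynamics of message passing on dense graphs, with applications to compressed sensing," *IEEE Trans. Inf. Theory*, 2011.

[4] E. Subag, "Following the ground states of full-RSB spherical spin glasses," *Commun. Pure Appl. Math.*, 2021.

[5] A. Montanari, "Optimization of the Sherrington–Kirkpatrick Hamiltonian," *FOCS*, 2019.

[6] A. El Alaoui, A. Montanari, and M. Sellke, "Optimization of mean-field spin glasses," *Ann. Probab.*, 2021.

[7] B. Huang and M. Sellke, "Tight Lipschitz hardness for optimizing mean field spin glasses," *Commun. Pure Appl. Math.*, 2025.

[8] B. Huang and M. Sellke, "Algorithmic threshold for multi-species spherical spin glasses," arXiv:2303.12172; and "Optimization algorithms for multi-species spherical spin glasses," *J. Stat. Phys.*, 2024.

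[9] D. Gamarnik and A. Jagannath, "The overlap gap property and approximate message passing algorithms for $p$-spin models," *Ann. Probab.*, 2021.

[10] D. Gamarnik, A. Jagannath, and A. S. Wein, "Hardness of random optimization problems for Boolean circuits, low-degree polynomials, and Langevin dynamics," *SIAM J. Comput.*, 2024.

[11] M. Sellke, "The threshold energy of low temperature Langevin dynamics for pure spherical spin glasses," *Commun. Pure Appl. Math.*, 2024.

[12] F. Benning and L. Döring, "Gradient span algorithms make predictable progress in high dimension," preprint, 2024.

[13] M. Celentano, A. Montanari, and Y. Wu, "The estimation error of general first order methods," *COLT*, 2020.

[14] D. Fu, C. Jones, Y. Sohn, and A. S. Wein, "Degree-$o(n)$ optimality of approximate message passing," arXiv:2611.35830.

[15] M. Simchowitz, A. El Alaoui, and B. Recht, "Tight query complexity lower bounds for PCA via finite sample deformed Wigner law," *STOC*, 2018.

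[16] A. Auffinger, G. Ben Arous, and J. Černý, "Random matrices and complexity of spin glasses," *Commun. Pure Appl. Math.*, 2013.

[17] R. Eldan, "Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation," *Probab. Theory Relat. Fields*, 2020.

[18] A. El Alaoui and A. Montanari, "An information-theoretic view of stochastic localization," *IEEE Trans. Inf. Theory*, 2022.

[19] I. Aden-Ali, "On the injective norm of sums of random tensors and the moments of Gaussian chaoses," preprint, 2025.

[20] A. Auffinger and W.-K. Chen, "The Parisi formula has a unique minimizer," *Commun. Math. Phys.*, 2015.

[21] R. J. Adler and J. E. Taylor, *Random Fields and Geometry*. Springer, 2007.

[22] V. H. de la Peña, T. L. Lai, and Q.-M. Shao, *Self-Normalized Processes*. Springer, 2009.
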